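\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fZ}{{\mathfrak Z}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\st}[1]{\medskip\par{\bf #1}}

\begin{document}

\begin{center}
{\Large\bf The dynamic feedback linearization problem for
control-affine systems in the generic case}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract.}\end{center}
It is proved that a generic control-affine system with $m\ge2$ controls
and $n\ge 2m$ states cannot be linearized on any open set by a dynamic
feedback of any dimension. In particular, it is not flat. For $n>2m$ the
control vector fields may be arbitrary and only the drift generic. The same
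conclusion holds for generic driftless systems with $m\ge3$ and
$n\ge\max\{2m-1,6\}$. The reason is that, in these dimensions, a Monge
parametrization of any order forces an algebraic differential equation on
the coefficients of the system. In the opposite direction, a generic
analytic system is shown to be flat if $m>(n-m)(n-m-1)$. Together with the
classical cases, this settles the generic problem for control-affine
systems with at most three controls and for driftless systems with at most
four controls.

\medskip
{\bf Key words:} Nonlinear control, dynamic feedback linearization,
flatness, Monge problem, genericity.

{\bf Mathematics subject classification:} 93B18, 93C10, 93B25, 58A30, 12H05.

\sect{1. Introduction and the statement of the main results.}

We study the control system
\begin{equation}\label{sys}
\dot x=f(x)+\sum_{i=1}^m u_i\,g_i(x),\qquad x\in\cO\subset\R^n,
\end{equation}
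where $\cO$ is open, the vector fields are of class $C^\infty$, and
$2\le m<n$. Put $c=n-m$. The system is called driftless if $f=0$. We work
only near points where $g_1,\dots,g_m$ are linearly independent. There, a
permutation of the coordinates and a static feedback bring (\ref{sys}) to
the form
\begin{equation}\label{nf}
\dot x'=u,\qquad \dot x''=A_0(x)+\sum_{i=1}^m u_iA_i(x),\qquad
x=(x',x'')\in\R^m\times\R^c,
\end{equation}
with $A_0=0$ in the driftless case.

Let $y$ take values in $\R^M$. A smooth map
\begin{equation}\label{par}
x=\varphi(t,y,\dot y,\dots,y^{(s)}),
\end{equation}
defined on some open set, is called a {\it Monge parametrization} of order
$s$ if the following two conditions hold.

(I) {\sl Formula (\ref{par}) turns every smooth function $y(\cdot)$ for
which it makes sense into a trajectory of the system.}

(II) {\sl At some point, the Jacobian matrix of $(x,u,\dot u,\dots,u^{(s)})$
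with respect to $(y,\dot y,\dots,y^{(2s+1)})$ has linearly independent rows.}

In (II), the control $u$ is found from $x$ and $\dot x$. The value of $x$ at
a point where (II) holds is called a {\it regular state} of the
parametrization. The regular states form an open set.

Suppose that a regular (that is, invertible) dynamic compensator and a change
of variables make the system linear and controllable \cite{CLM}. Then the
Brunovsk\'y coordinates of the closed loop give a Monge parametrization. A
system is {\it flat} \cite{FLMR} if $x$ and $u$ can be expressed through $m$
functions of $x,u,\dot u,\dots$ and their derivatives, and then it has a
Monge parametrization too. So a system without Monge parametrizations is
neither flat nor linearizable by any dynamic feedback, endogenous or not.

The oldest nonlinear class of this kind in control theory is the class of
triangular systems of Korobov \cite{Kor}. Static feedback linearization was
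characterized in \cite{JR}, and flatness extends both. Korobov and Pavlichkov
\cite{KP} enlarged the triangular class in another direction and obtained
global controllability for systems that are not feedback linearizable. A
basic question about exact linearization is how far it reaches. If
compensators of arbitrarily large dimension are allowed, can a typical system
be linearized?

The question goes back to Monge. Hilbert \cite{Hil} found an underdetermined
equation without a parametrization, and Cartan \cite{Car} characterized the
parametrizable distributions of rank two. In control terms, this case covers
systems with one control \cite{CLM} and driftless systems with two controls
\cite{MR1}. For more controls, the main known obstruction is that of Rouchon
\cite{Rou} and Sluis \cite{Slu}: the set of admissible velocities must be
ruled by lines. Rouchon deduced that a generic system $\dot x=F(x,u)$ is not
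linearizable. For system (\ref{sys}), however, the set of velocities is an
affine space, so this condition is always satisfied. Indeed, generic systems
(\ref{sys}) with $c=1$ are linearizable \cite{CLM}, and so are generic
driftless systems with $c=2$ \cite{MR2}.

The difficulty in the other cases is that all orders $s$ have to be excluded
at once \cite{FLMRopen}. For $n=4$, $m=2$, Pomet \cite{Pom} described the
systems with a flat output depending on $(x,u)$. Avanessoff and Pomet
\cite{AP} conjectured that the remaining ones have no parametrization, and
proved a lower bound on its possible order. Recent criteria fix the dimension
of the compensator, the type of the compensator, or the arguments of the flat
output \cite{GKS,Lev,NRL,HGS}. We know of no earlier proof that a generic
system (\ref{sys}) is not linearizable, for any pair $(n,m)$ with $m\ge2$.

Our main results are the following theorems 1.1--1.3. The word ``residual''
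refers to the topology of uniform convergence of all derivatives on compact
sets.

\st{Theorem 1.1.} {\sl System (\ref{sys}) has no Monge parametrization,
whatever $M$ and $s$, in each of the following cases:

(a) $n\ge 2m$, and $(f,g_1,\dots,g_m)$ belongs to a certain residual set;

(b) $f=0$, $m\ge3$, $n\ge\max\{2m-1,6\}$, and $(g_1,\dots,g_m)$ belongs to a
certain residual set;

(c) $n>2m$, the fields $g_1,\dots,g_m$ are arbitrary, and $f$ belongs to a
certain residual set depending on them.}

\st{Theorem 1.2.} {\sl Let $n\ge2m$. For all $M$ and $s$ there is a nonzero
polynomial $P$ with integer coefficients, in finitely many of the components
of $A_0,\dots,A_m$ and of their partial derivatives, with the following
property. If system (\ref{nf}) has a Monge parametrization with these $M$ and
$s$, then $P$ vanishes at all its regular states. The same holds in the class
of driftless systems, with $P$ depending on $A_1,\dots,A_m$ only, for the
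dimensions of case (b).}

\st{Theorem 1.3.} {\sl Let $m\ge c^2-c+1$. There is a nonzero polynomial in
the components of $A_0,\dots,A_m$ and their first derivatives with the
following property. If system (\ref{nf}) is real analytic and the polynomial
does not vanish at $x^0$, then the system is flat on an open set of jets of
trajectories, which can be chosen over any neighborhood of $x^0$. The flat
output has the form $y_1(x),\dots,y_{m-1}(x),y_m(x,u)$. The same holds in the
class of driftless systems.}

\medskip
Thus a generic analytic system (\ref{sys}) with $m=2$ or $m=3$ is
linearizable if and only if $n\le2m-1$. A generic analytic driftless system
with $m=3$ or $m=4$ is linearizable if and only if $n\le m+2$. In both cases
it is then flat. For $n=4$, $m=2$, theorem 1.1 gives the conclusion
conjectured in \cite{AP} for generic systems.

\st{Example 1.1.} Assign distinct primes $p(i,l,\beta)$ to the triples in
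which $0\le i\le m$, $1\le l\le c$, and $\beta$ is a multi-index. Consider
(\ref{nf}) with the entire coefficients
$$A_i^l(x)=\sum_\beta e^{-\sqrt{p(i,l,\beta)}}\;\frac{x^\beta}{\beta!}.$$
By the Lindemann--Weierstrass theorem, their derivatives at the origin are
algebraically independent over $\Q$. Hence no polynomial $P$ of theorem 1.2
vanishes at the origin. By analyticity, none vanishes on an open set. So for
$n\ge2m$ this system is nowhere linearizable by dynamic feedback.

\st{Remark 1.1.} The inequality in case (c) is sharp. If
$A_1=\dots=A_m=0$ and $n\le 2m$, then (\ref{nf}) is a triangular system with
two blocks. For a generic $A_0$ it is linearizable by static feedback near
generic points. On the other hand, theorems 1.1 and 1.3 leave a gap. We do not
decide the generic case for $c<m\le c^2-c$ or, for driftless systems, for
$c+1<m\le c^2-c$. The first undecided pairs $(n,m)$ are $(7,4)$ and $(8,5)$
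respectively. Also, theorem 1.2 only asserts the existence of $P$; it does not
provide a test for an individual system.

\st{Remark 1.2.} Two difficulties arise in the proof of theorem 1.1.

A) Condition (I) is an overdetermined system for $\varphi$, but the usual
count of jets does not apply. The unknown $\varphi$ depends on arbitrarily
many variables, while the generic data depend on only $n$. We therefore vary
the system together with its parametrization, and count only the derivatives
transverse to the level sets of one function $\psi(x)$. All other derivatives
are absorbed in a Noetherian ring.

B) For $n=2m$, and in the driftless case, the relations that come from the
highest derivative of one arbitrary function do not suffice. A second
function may act in a new direction only at a much lower order. Lemma 3.3
extracts the corresponding relation without any bound on this difference of
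orders.

\st{Remark 1.3.} Linearization by K\"ahler differentials is due to Johnson
\cite{Joh}. The finiteness argument is modeled on noncharacteristic
restriction of ${\cal D}$-modules \cite{Kas}. The foliation in section 4 is
built by the Cartan--K\"ahler method \cite{BCG}, from a regular isotropic flag
as in Gromov's construction of horizontal submanifolds \cite{Gro}. The idea of
looking for forms of low class in the Pfaffian system is used for $c=2$ in the
driftless result of \cite{MR2}.

\sect{2. The reduction of the main results to a statement on differential
fields and to a sufficient condition of flatness.}

Let $X_0=A_0\cdot\partial/\partial x''$ and
$X_i=\partial/\partial x_i+A_i\cdot\partial/\partial x''$, $1\le i\le m$, be
the vector fields of (\ref{nf}). For vectors $v,v'$ with components indexed by
$0,\dots,m$, put
$$\Omega(v,v')=\sum_{i,j=0}^m v_iv'_j\,(X_iA_j-X_jA_i),\qquad
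\Gamma(v)=\sum_{i=0}^m v_i\frac{\partial A_i}{\partial x''}.$$
Thus $\Omega=(\Omega^1,\dots,\Omega^c)$ is a skew-symmetric vector-valued
form, and $\Gamma(v)$ is a $c\times c$ matrix. The coordinate vectors are
denoted by $e_0,\dots,e_m$. A vector $b$ with $m$ components is identified
with $(0,b)$, and we write $a=(1,u)$. In the driftless case
$\Omega(b,a)=\Omega(b,u)$.

Put $\theta=dx''-\sum_{i\ge1}A_i\,dx_i$. We have
$dA_j=\sum_{i\ge1}(X_iA_j)\,dx_i+\Gamma(e_j)\theta$ and
$\dot A_i=\sum_j a_jX_jA_i$. Hence the time derivative of $\theta$ is
\begin{equation}\label{var}
\dot\theta=\sum_{j\ge0}a_j\,dA_j-\sum_{i\ge1}\dot A_i\,dx_i
=\Gamma(a)\theta+\Omega(dx',a).
\end{equation}

Let $K$ be a field of characteristic zero with commuting derivations
$\partial_t$ and $\partial_{jk}$, where $1\le j\le M$ and $k\ge0$. Assume that
$K$ is generated by the following elements:
\begin{itemize}
\item $t$ and $y_{jk}$, on which the derivations act as partial derivatives;
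\item $x_1,\dots,x_n$ and all their derivatives;
\item $A^l_{i,\beta}$, which stand for
$(\partial^\beta A^l_i/\partial x^\beta)\circ\varphi$.
\end{itemize}
We call $K$ a {\it formal parametrization} of order $s$ if the following
conditions hold.

(P1) $\partial_*A^l_{i,\beta}=\sum_{r=1}^nA^l_{i,\beta+1_r}\,\partial_*x_r$
for each of the derivations $\partial_*$. Here $1_r$ is the $r$-th unit
multi-index.

(P2) $\partial_{jk}x=0$ for $k>s$.

(P3) $Dx''=A_0+\sum_{i\ge1}u_iA_i$, where
$D=\partial_t+\sum y_{j,k+1}\partial_{jk}$ and $u=Dx'$.

(P4) The gradients of the components of $x,u,Du,\dots,D^su$ with respect to
the variables $y_{jk}$ are linearly independent over $K$.

By (P1) and (P2), $D$ is a well-defined derivation of $K$. The coefficients
of $\Omega$ and $\Gamma$ are now regarded as elements of $K$.

The letters (a), (b), (c) will refer to the dimensions in theorem 1.1, with
all $A^l_{0,\beta}$ equal to zero in case (b). In these three cases put,
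respectively,
$$I=\{0,\dots,m\},\qquad I=\{1,\dots,m\},\qquad I=\{0\}.$$

\st{Theorem 2.1.} {\sl In each of the cases (a), (b), (c), and for every
formal parametrization, the elements $A^l_{i,\beta}$ with $i\in I$ are
algebraically dependent over the field $F$ generated over $\Q$ by the
$A^l_{i,\beta}$ with $i\notin I$.}

\medskip
Let us deduce theorem 1.1. Fix a countable dense subset of $\cO$. At each of
its points, require the Taylor coefficients of the varying vector fields to be
algebraically independent over a countable field $F_0$. In cases (a) and (b)
take $F_0=\Q$. In case (c) let $F_0$ be generated by the Taylor coefficients
of $g_1,\dots,g_m$ at that point. These are countably many open and dense
conditions, so they define a residual set.

Suppose that a system from this set has a Monge parametrization. Then one of
the chosen points, $x^0$, is a regular state. Split $f=(f',f'')$ and the matrix
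$g=(g',g'')$ into blocks of $m$ and $c$ rows, with $g'(x^0)$ invertible. Then
$$(A_1,\dots,A_m)=g''(g')^{-1},\qquad A_0=f''-g''(g')^{-1}f'.$$
On jets of each order, the passage from $(f,g)$ to $(f',g',A_0,\dots,A_m)$ is
birational. So the Taylor coefficients at $x^0$ of the $A_i$, $i\in I$, are
algebraically independent over $F_0$, and those of the other $A_i$ lie in
$F_0$.

It follows that the Taylor series of the derivatives of the $A_i^l$,
$i\in I$, are algebraically independent over $F_0[[x-x^0]]$. Indeed, given a
relation, let $d$ be the least order of vanishing of its coefficients. The
terms of degree $d$ would give a relation over $F_0$ between the constant
terms of these series.

Now replace all functions by their Taylor series at a point over $x^0$ where
(II) holds. Composition with $\varphi$ is injective on formal series, since
$\varphi$ is a submersion. In the field of fractions we obtain a formal
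parametrization that contradicts theorem 2.1. This proves theorem 1.1.

Next we deduce theorem 1.2; here $F=\Q$. Let $B$ be the polynomial ring over
$\Q$ in $t$, the $y_{jk}$, the $A^l_{i,\beta}$ with $i\in I$, and symbols for
$x$ and all its derivatives with respect to $t$ and the $y_{jk}$, $k\le s$.
The rules (P1), (P2) define commuting derivations of $B$. Let $J$ be the
differential ideal generated by (P3). Let $\Delta$ be one of the finitely many
maximal minors of the matrix in (II).

Suppose that $J$ contains no product $\Delta^NP_\Delta$ with $N\ge0$ and
$0\ne P_\Delta\in\Q[A^l_{i,\beta}]$. By lemma 5.2, some prime differential
ideal containing $J$ contains no such product either. The field of fractions
of the quotient then contradicts theorem 2.1. Hence $\Delta^NP_\Delta\in J$
for some $N$ and some $P_\Delta\neq0$. Every element of $J$ vanishes on every
smooth parametrization. So we can take for $P$ an integer multiple of
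$\prod_\Delta P_\Delta$.

Theorem 1.3 follows from the next statement.

\st{Theorem 2.2.} {\sl Let system (\ref{nf}) be real analytic. Assume that,
for the form $\Omega$ at $x^0$, there are $b_1,\dots,b_c,u^0\in\R^m$ such
that:

1) $\Omega^k(b_i,b_j)=0$ for all $i,j$ and all $k<c$;

2) the linear forms $\Omega^k(b_i,\cdot)$ on $\R^m$, where $i<c$ and $k<c$,
are linearly independent;

3) the vectors $\Omega(b_i,(1,u^0))$, $1\le i\le c$, form a basis of $\R^c$.

Then the system is flat in the sense of theorem 1.3.}

\medskip
Indeed, for $c=1$ the assumptions only say that $\Omega\ne0$. Let $c\ge2$ and
$m\ge c+(c-1)^2$. Choose a basis of $\R^m$ that contains vectors
$b_1,\dots,b_c$ and $h_{ik}$, where $1\le i,k<c$. Put
$$\Omega^k(b_i,h_{ik})=1,\qquad \Omega^c(b_c,h_{11})=1,\qquad
u^0=\sum_ih_{ii}.$$
Let $\Omega(e_0,\cdot)=0$, and let all other values on basis vectors, apart
from those forced by skew symmetry, be zero. Then 1)--3) hold. This $\Omega$
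is realized by the first jet of a driftless system.

For a variable $\Omega$, correct $b_2,\dots,b_c$ successively. Add to $b_j$ a
combination of the $h_{ik}$ with $i<j$ so as to satisfy 1) for all $i<j$. Each
step is a square linear system that is nonsingular in the example. So the
corrected $b_j$ are rational functions of $\Omega$. Conditions 2), 3) hold
where certain rational functions, nonzero in the example, do not vanish. The
product of their numerators and of all denominators is the polynomial
required in theorem 1.3.

\sect{3. Proof of theorem 2.1.}

Assume that the $A^l_{i,\beta}$, $i\in I$, are algebraically independent over
$F$. Decreasing $s$ if necessary, we may assume that $\partial_{js}x\ne0$ for
some $j$. We call $\partial_t$ and the $\partial_{jk}$ with $k\le s$ the
{\it basic} derivations.

Let $Y$ be the set of all $y_{jk}$ with $k>s$, and let $K_0$ be the subfield
generated by the remaining generators of $K$. It is stable under the basic
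derivations and is annihilated by the others. Hence $K=K_0(Y)$ is a purely
transcendental extension.

For $h\in K$ define the linearization operators
$$\ell_j(h)=\sum_k(\partial_{jk}h)\,D^k\in K[D],\qquad 1\le j\le M.$$
They satisfy $\ell_j(Dh)=D\circ\ell_j(h)$. Put
$$\Phi_j=\ell_j(x'),\qquad \Theta_j=\ell_j(x'')-\sum_{i\ge1}A_i\,\ell_j(x_i).$$
The computation (\ref{var}) gives
\begin{equation}\label{lin}
(D-\Gamma(a))\circ\Theta_j=\Omega(\Phi_j,a),
\end{equation}
where the coefficients of $\Omega(\cdot,a)$ multiply $\Phi_j$ on the left. In
particular, $\Theta_j$ has order less than $s$, that is,
\begin{equation}\label{hor}
\partial_{js}x''=\sum_{i\ge1}A_i\,\partial_{js}x_i .
\end{equation}

\st{Lemma 3.1.} {\sl 1) The map $b\mapsto\Omega(b,a)$ from $K^m$ to $K^c$ is
injective in cases (a) and (c). In case (b) its kernel is $Ku$.

2) After renumbering the $y_j$, put $\partial=\partial_{1s}$ and
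$b_1=\partial x'$. Then $w:=\Omega(b_1,a)\neq0$, and the vectors $Dx$ and
$\partial x$ are linearly independent.}

\st{Proof of lemma 3.1.} By (P4), there are $K$-linear combinations of the
$\partial_{jk}$ that annihilate $x$ and take any prescribed values on $u$. By
(P1), they annihilate all $A^l_{i,\beta}$. So $u_1,\dots,u_m$ are
algebraically independent over the field generated by the $A^l_{i,\beta}$.
Therefore the rank of $\Omega(\cdot,a)$ is at least its rank at any rational
value of $u$.

In cases (a) and (c) take $u=0$. The entry $\Omega^l(e_i,e_0)$ is
$A^l_{0,1_i}$ plus terms that contain none of these $mc$ elements. So the
entries are algebraically independent, and the rank is $m$ because $c\ge m$.
In case (b) take $u=e_m$. The entries $\Omega^l(e_i,e_m)$, $i<m$, are likewise
independent, and $c\ge m-1$. Since $\Omega(u,u)=0$, this proves 1).

By (\ref{hor}), some $\partial_{js}x'$ is nonzero; let it be the one with
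$j=1$. In cases (a) and (c), part 1) gives $w\ne0$. The independence of $Dx$
and $\partial x$ follows from (\ref{hor}), (P3), and $A_0\ne0$.

In case (b) it suffices to find $j$ with $\partial_{js}x'\notin Ku$. Suppose
there is none. By (P4) there is a largest $k$ such that
$\partial_{jk}x'\notin Ku$ for some $j$. By (\ref{lin}), $\Theta_j$ has order
less than $k$, so $\partial_{jk}x''=\sum A_i\,\partial_{jk}x_i$. Apply
$\partial_{1s}$ to this equality, apply $\partial_{jk}$ to (\ref{hor}) written
for the index $1$, and subtract. We get
$\Omega(\partial_{1s}x',\partial_{jk}x')=0$. Since $\partial_{1s}x'$ is a
nonzero multiple of $u$, this contradicts 1). The lemma is proved.

\medskip
We now introduce the universal variation of the system and of its
parametrization. Consider the $K_0$-space of K\"ahler differentials of $K_0$
over $\Q$, with the universal derivation $\delta$. The basic derivations act on
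it by
$$\partial_*(h\,\delta h')=(\partial_*h)\,\delta h'+h\,\delta\partial_*h',$$
and these actions commute \cite{Joh}. Put
$$\alpha^l_{i,\beta}=\delta A^l_{i,\beta}
-\sum_rA^l_{i,\beta+1_r}\,\delta x_r .$$
This is the variation of a coefficient of the system at a fixed state. From
(P1) we obtain
\begin{equation}\label{chain}
\partial_*\alpha^l_{i,\beta}=\sum_r(\partial_*x_r)\,\alpha^l_{i,\beta+1_r}.
\end{equation}
Let $\fM$ be the quotient of the space of differentials by the span of
$\delta t$, the $\delta y_{jk}$, and the $\alpha^l_{i,\beta}$ with
$i\notin I$. The basic derivations act on $\fM$. Let $\fA\subset\fM$ be the
span of the $\alpha^l_{i,\beta}$ with $i\in I$.

\st{Lemma 3.2.} {\sl The elements $\alpha^l_{i,\beta}$, $i\in I$, are linearly
independent in $\fM$ over $K_0$.}

\st{Proof of lemma 3.2.} By our assumption, the differentials of the
$A^l_{i,\beta}$, $i\in I$, are linearly independent among the K\"ahler
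differentials of $K_0$ over $F$. A relation between the $\alpha^l_{i,\beta}$
in $\fM$ puts the same combination of these differentials into the span of the
differentials of $t$, $x_r$, and $y_{jk}$, $k\le s$. Hence the space of
relations has finite dimension.

By (\ref{chain}), applying $\partial$ to a relation gives a relation. Write
the terms of a nonzero relation with the largest $|\beta|$ as a vector of
homogeneous polynomials in $\zeta_1,\dots,\zeta_n$. Applying $\partial$
multiplies this vector by the nonzero form $\sum(\partial x_r)\zeta_r$. So one
nonzero relation would produce relations of arbitrarily high order, which is
impossible. The lemma is proved.

\medskip
Extend $\delta$ to a derivation from $K$ to $\fM_K=K\otimes_{K_0}\fM$ by
$\delta Y=0$. Let the non-basic derivations act by zero on $\fM$. Then all
derivations act on $\fM_K$ and commute with $\delta$, and so does $D$. Put
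$$\xi=\delta x'\in\fM^m,\qquad z=\delta x''-\sum_{i\ge1}A_i\xi_i\in\fM^c,\qquad
\alpha(v)=\sum_iv_i\alpha_i,$$
where $\alpha_i=(\alpha^l_{i,0})_{l=1}^c$. Then
\begin{equation}\label{dA}
\delta A_j=\sum_{i\ge1}(X_iA_j)\,\xi_i+\Gamma(e_j)z+\alpha_j .
\end{equation}
Apply $\delta$ to (P3) and to (\ref{hor}), and compute as in (\ref{var}). This
gives
\begin{eqnarray}
Dz&=&\Gamma(a)z+\Omega(\xi,a)+\alpha(a),\label{C0}\\
\partial z&=&\Gamma(b_1)z+\Omega(\xi,b_1)+\alpha(b_1).\label{C1}
\end{eqnarray}

By an {\it operator} we mean a finite sum of monomials in the basic
derivations, with coefficients from $K$ written on the left. Operators will be
applied only to $K_0$ and $\fM$, so we discard the terms that contain other
derivations. In this sense $D$ and its powers are operators.

For a polynomial $\Psi$ in $n$ variables with rational coefficients, and for
$b\in K^m$, write
$$\psi=\Psi(x)\in K_0,\qquad \eta(b)=\sum_{i=1}^mb_i\,(X_i\Psi)(x).$$
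By (\ref{hor}), $\partial\psi=\eta(b_1)$. The next lemma, which is proved in
section 3.1, supplies the relation mentioned in remark 1.2 B).

\st{Lemma 3.3.} {\sl In cases (a) and (b) there is $b_2\in K^m$ with the
following properties. In case (a), $b_1,b_2$ are linearly independent. In case
(b), $u,b_1,b_2$ are linearly independent. For every row $\pi\in K^c$ with
$\pi w=0$ there are rows of operators $Q,Q_1,\dots,Q_L$ such that
\begin{equation}\label{C2}
Qz=\pi\bigl(\Gamma(b_2)z+\Omega(\xi,b_2)+\alpha(b_2)\bigr)
\end{equation}
and, for every $\Psi$,}
\begin{equation}\label{comm}
Q\circ\psi-\psi\,Q=\eta(b_2)\,\pi+\sum_{l=1}^L(D^l\psi)\,Q_l .
\end{equation}

We have no bound on the order of $Q$. To remove the last sum in (\ref{comm}),
we restrict the relations to jets of trajectories along which $\psi$ is
constant. The next lemma shows that this can be done without losing any
nondegeneracy.

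\st{Lemma 3.4.} {\sl Let $0\ne G\in K_0[Y]$ and $L\ge1$. There are a
polynomial $\Psi$ with rational coefficients and a homomorphism of
$K_0$-algebras $K_0[Y]\to K_0$, $h\mapsto h^*$, such that}
$$\partial\psi\ne0,\qquad G^*\ne0,\qquad (D^l\psi)^*=0,\quad l=1,\dots,L.$$

\st{Proof of lemma 3.4.} Let $\lambda=(\lambda_\beta)$ be the coefficients of
a general polynomial $\Psi$ of degree at most $L$. Put
$$H_0=\sum\lambda_\beta\,\partial(x^\beta),\qquad
H_l=\sum\lambda_\beta\,D^l(x^\beta),\quad 1\le l\le L.$$
The difference $H_l-H_0\,y_{1,s+l}$ contains no $y_{1k}$ with $k\ge s+l$. So,
for $H_0\neq0$, the equations $H_1=\dots=H_L=0$ have a unique solution
$$y_{1,s+l}=R_l(\lambda,Y')\in K_0[\lambda,Y',H_0^{-1}],\qquad 1\le l\le L,$$
where $Y'$ is the set of the other variables from $Y$.

We claim that $G(R,Y')$ is a nonzero rational function of $(\lambda,Y')$. Let
$\lambda$ take values in $K$. Then the jet of order $L$ of $\Psi$ at $x$ can be
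prescribed arbitrarily. Since $Dx$ and $\partial x$ are independent, we can
choose the first derivative so that $H_0=1$ and $H_1=0$. Next, $H_l$ equals
$\Psi^{(l)}(x)(Dx,\dots,Dx)$ plus terms with lower derivatives of $\Psi$. So we
can achieve $H_2=\dots=H_L=0$ successively. For this $\lambda$, uniqueness
gives $R_l(\lambda,Y')=y_{1,s+l}$. Hence $G(R,Y')=G\ne0$, and the claim
follows.

Now choose rational values of $\lambda$ and $Y'$ at which $H_0$ and $G(R,Y')$
do not vanish, and send $y_{1,s+l}$ to the value of $R_l$. The lemma is proved.

\medskip
We complete the proof of theorem 2.1. In cases (a) and (b), apply lemma 3.3 to
a basis $\pi_1,\dots,\pi_{c-1}$ of the rows annihilating $w$, with a common
$L\ge1$. In case (c), take $L=1$ and ignore everything that refers to $b_2$,
$\pi_\nu$ and $Q$.

Let $G$ be a common denominator of the finitely many coefficients introduced
so far, multiplied by the numerators of nonzero minors that express the
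following properties:
\begin{itemize}
\item the value of the rank of $\Omega(\cdot,a)$, and $w\ne0$;
\item the independence of $\pi_1,\dots,\pi_{c-1}$;
\item the independence of the vectors in lemma 3.3.
\end{itemize}
The polynomial $G$ does not depend on $\Psi$. Choose $\Psi$ and the
homomorphism from lemma 3.4. Relations (\ref{C0})--(\ref{C2}) hold in
$K_0[Y,G^{-1}]\otimes_{K_0}\fM$. So the homomorphism can be applied to their
coefficients, and also to those of (\ref{comm}). We do this and omit the
asterisks. From now on all coefficients lie in $K_0$, all relations hold in
$\fM$, and the listed properties remain true.

Put $\nabla=(\partial\psi)^{-1}\partial$, and replace every other basic
derivation $\partial_*$ by
$$\partial_*'=\partial_*-(\partial_*\psi)\nabla .$$
These are the partial derivatives in the coordinates in which $\psi$ replaces
$y_{1s}$, so they commute. Let $\cR$ be the ring of differential operators in
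the $\partial'_*$ with coefficients in $K_0$. It is left Noetherian, because
its associated graded ring is a polynomial ring in finitely many variables
over a field. We have $[\nabla,\cR]\subset\cR$. Every operator with
coefficients in $K_0$ is uniquely a sum $\sum r_k\nabla^k$ with $r_k\in\cR$.
Since $[\nabla^k,\psi]=k\nabla^{k-1}$, it commutes with $\psi$ if and only if
it belongs to $\cR$.

By lemma 3.4 and (\ref{comm}), the specialized operator $D$ and the entries of
$Q-\eta(b_2)\pi\nabla$ commute with $\psi$. Hence they lie in $\cR$. Put
$$\fZ=\cR z_1+\dots+\cR z_c\subset\fM,\qquad
b=b_2-\frac{\eta(b_2)}{\eta(b_1)}\,b_1 .$$
Modulo $\fZ$, relations (\ref{C0})--(\ref{C2}) give
\begin{equation}\label{evol}
\eta(b_1)\nabla z\equiv\Omega(\xi,b_1)+\alpha(b_1),
\end{equation}
\begin{equation}\label{alg}
\Omega(\xi,a)\equiv-\alpha(a),\qquad
\pi_\nu\Omega(\xi,b)\equiv-\pi_\nu\alpha(b),\quad 1\le\nu\le c-1 .
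\end{equation}
Regard (\ref{alg}) as a linear algebraic system for $\xi_1,\dots,\xi_m$. It has
three properties.

First, its matrix has rank $m$. In cases (a) and (c) this is lemma 3.1. In
case (b) the kernel is contained in $K_0u$. If $u$ were in the kernel, then
$\Omega(b,u)$ would be a multiple of $w=\Omega(b_1,u)$. Then $b$ would be a
combination of $b_1$ and $u$, contrary to lemma 3.3.

Second, it has more than $m$ equations. Indeed, $2c-1>m$ in cases (a) and (b),
and $c>m$ in case (c).

Third, its right-hand sides are linearly independent. This follows from lemma
3.2. In case (a) we use the independence of $a$ and $b$, in case (b) that of
$u$ and $b$, and in case (c) the equality $\alpha(a)=\alpha_0$.

Let $\fA_N\subset\fA$ be the $\cR$-module generated by the
$\nabla^k\alpha^l_{i,0}$ with $k\le N$. Then $\nabla\fA_N\subset\fA_{N+1}$. By
the first property, all $\xi_i$ lie in $\fZ+\fA_0$. Hence (\ref{evol}) gives
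$$\nabla\fZ\subset\fZ+\fA_0 .$$
By the other two properties, elimination of $\xi$ yields a nonzero $K_0$-linear
combination $\gamma$ of the $\alpha^l_{i,0}$ such that $\gamma\in\fZ$. Now
lemma 5.1 provides $N\ge1$ with
\begin{equation}\label{last}
\nabla^N\gamma\in\fA_{N-1}.
\end{equation}

It remains to show that (\ref{last}) is impossible. Let $q=(q^l_i)$, $i\in I$,
be an array of polynomials in $n$ variables with rational coefficients. By
lemma 3.2, the substitution
$$\alpha^l_{i,\beta}\mapsto\frac{\partial^\beta q^l_i}{\partial x^\beta}(x)$$
defines a $K_0$-linear map $\fA\to K_0$. By (\ref{chain}), it commutes with the
basic derivations. Thus each element of $\fA$ defines a $K_0$-valued function
$H(q)$. On such functions put
$$(\Lambda H)(q)=H(\Psi q)-\psi H(q).$$
The operator $\Lambda$ commutes with $\cR$, annihilates the functions defined
by the $\alpha^l_{i,0}$, and satisfies $\Lambda\nabla-\nabla\Lambda=1$. So
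$\Lambda^N$ annihilates the functions that come from $\fA_{N-1}$, while
$\Lambda^N\nabla^N\gamma=N!\,\gamma$. But $\gamma(q)\neq0$ for a suitable
constant array $q$. This contradicts (\ref{last}). Theorem 2.1 is thus reduced
to lemma 3.3.

\sect{3.1. Proof of lemma 3.3.}

Let $\cE$ be the skew field of formal series $\sum_{k\le k_0}h_kD^k$,
$h_k\in K$, with the multiplication rule
$$D^k\circ h=\sum_{l\ge0}\binom kl(D^lh)\,D^{k-l}.$$
We write $O(D^k)$ for a series of order at most $k$, and $[\,\cdot\,]_0$ for the
coefficient of $D^0$. The series with coefficients in $\fM_K$ form an
$\cE$-bimodule under the same rule. We apply $\delta$ to series
coefficientwise. It obeys the Leibniz rule, because it commutes with $D$.

In case (a) put $S=\{1\}$. In case (b) put $S=\{0,1\}$ and introduce one more
column, which corresponds to changes of time. Namely, let $\ell_0(h)$ be the
element $Dh$, regarded as a series of order zero. Then $\Phi_0=u$ and
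$\Theta_0=0$, and (\ref{lin}) holds for $j=0$ too.

Every $\ell_j$ commutes with $\delta$ and satisfies
$$\ell_j(hh')=h\,\ell_j(h')+h'\ell_j(h),\qquad
\ell_j(A_i)=\sum_{r=1}^m(X_rA_i)\Phi_{rj}+\Gamma(e_i)\Theta_j,$$
where $\Phi_{rj}$ are the components of $\Phi_j$. Apply $\delta$ to the
definition of $\Theta_j$ and substitute $\delta x''=z+\sum A_i\xi_i$. We get
$$\delta\Theta_j=\ell_j(z)+\sum_{i=1}^m\xi_i\,\ell_j(A_i)
-\sum_{r=1}^m(\delta A_r)\Phi_{rj}.$$
By (\ref{dA}), this means that
\begin{equation}\label{dT}
\delta\Theta_j=\ell_j(z)
-\sum_{r=1}^m\bigl(\Gamma(e_r)z+\Omega(\xi,e_r)+\alpha_r\bigr)\Phi_{rj}
+\Gamma(\xi)\Theta_j .
\end{equation}

We first show that some column $\Phi_j$ is not a right $\cE$-linear combination
of the columns with indices in $S$. The rows $R\in K[D]^m$ of order at most $s$
form a left $K$-space of dimension $m(s+1)$. The equality $R\Phi_1=0$ imposes at
most $2s+1$ linear conditions, and $R\Phi_0=0$ at most $s+1$. Since $m\ge2$ in
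case (a) and $m\ge3$ in case (b), some $R\neq0$ annihilates all $\Phi_j$ with
$j\in S$. If it annihilated all the columns, the gradients of the components of
$x',Dx',\dots,D^sx'$ would be dependent, contrary to (P4). Renumber so that
$\Phi_2$ is not such a combination.

The leading coefficients of the $\Phi_j$, $j\in S$, are $b_1$ and, in case (b),
$u$. They are independent by lemma 3.1. Choose $|S|$ components on which they
remain independent. The corresponding square submatrix of $(\Phi_j)_{j\in S}$
is invertible over $\cE$. Hence we can cancel these components of $\Phi_2$ by
adding a right combination of the $\Phi_j$, $j\in S$. The result is nonzero.
Multiply it on the right by a power of $D$ so that its order becomes zero.

We obtain series $T_j$, $j\in S\cup\{2\}$, such that $T_2$ is a power of $D$ and
\begin{equation}\label{test}
\sum_j\Phi_jT_j=b_2+O(D^{-1}),\qquad \sum_j\Theta_jT_j=O(D^{-1}).
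\end{equation}
The second equality follows from the first one and (\ref{lin}). The vector
$b_2$ is nonzero and its chosen components vanish. So it has the required
independence property.

By (\ref{lin}), $\Theta_1=wD^{s-1}+O(D^{s-2})$. Fix a row $\rho\in K^c$ with
$\rho w=1$. For a row $\pi$ with $\pi w=0$, put
$$\Pi=\pi-(\pi\Theta_1)(\rho\Theta_1)^{-1}\rho .$$
Then $\Pi=\pi+O(D^{-1})$ and $\Pi\Theta_1=0$.

Apply $\delta$ to the second equality in (\ref{test}), and multiply by $\Pi$ on
the left. All terms $\Pi\Theta_j\,\delta T_j$ vanish, since $\Theta_0=0$,
$\Pi\Theta_1=0$, and $\delta T_2=0$. Therefore
$$\Pi\sum_j(\delta\Theta_j)T_j=O(D^{-1}).$$
Substitute (\ref{dT}), use (\ref{test}), and take the coefficient of $D^0$. The
result is (\ref{C2}) with
$$Qz=\Bigl[\,\Pi\sum_j\ell_j(z)T_j\Bigr]_0 .$$
The order of $\sum\ell_j(z)T_j$ is bounded by a number $L$ that does not depend
on $z$. So only finitely many terms contribute, and $Q$ is a row of operators.

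Finally we prove (\ref{comm}). We have
$\ell_j(\psi z)=\psi\,\ell_j(z)+z\,\ell_j(\psi)$. By (\ref{test}) and the chain
rule,
$$\sum_j\ell_j(\psi)T_j=\eta(b_2)+O(D^{-1}).$$
The multiplication rule gives
$\Pi\circ\psi=\psi\Pi+\sum_{l\ge1}(D^l\psi)\Pi_l$, where the series
$\Pi_l=O(D^{-l})$ do not depend on $\psi$. Hence (\ref{comm}) holds with
$$Q_lz=\Bigl[\,\Pi_l\sum_j\ell_j(z)T_j\Bigr]_0,$$
and $Q_l=0$ for $l>L$. This proves lemma 3.3, and with it theorems 2.1, 1.1
and 1.2.

\sect{4. Proof of theorem 2.2.}

\st{Lemma 4.1.} {\sl Under assumptions 1)--3) of theorem 2.2, there are analytic
functions $y_1,\dots,y_{m-1}$ and $p_1,\dots,p_{c-1}$ near $x^0$ such that:

1) the forms $dy_1,\dots,dy_{m-1},\theta^c$ are independent, and their common
kernel at $x^0$ is spanned by the vectors $\sum_r(b_i)_rX_r$, $1\le i\le c$;

2) the forms $\omega^k=\theta^k-p_k\theta^c$, $k<c$, are linear combinations
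of $dy_1,\dots,dy_{m-1}$.}

\st{Proof of lemma 4.1.} First regard the $p_k$ as additional coordinates. At
the point $(x^0,0)\in\R^n\times\R^{c-1}$ we have
$$d\omega^k=d\theta^k-dp_k\wedge\theta^c,\qquad
d\theta(X_i,X_j)=-\Omega(e_i,e_j),\quad 1\le i,j\le m.$$
Let $v_0=\partial/\partial x_n$, so that $\theta^c(v_0)=1$ and $\omega^k(v_0)=0$.
For $1\le i\le c$, let $v_i$ be the lift of $\sum_r(b_i)_rX_r$ whose
$p$-components are determined by $d\omega^k(v_0,v_i)=0$. By assumption 1), all
$\omega^k$ and $d\omega^k$ vanish on the span of $v_0,\dots,v_c$.

The linear forms
\begin{equation}\label{polar}
\omega^k,\qquad d\omega^k(v_i,\cdot),\qquad 1\le k<c,\quad 0\le i<c,
\end{equation}
are independent. Indeed, $dp_k$ occurs only in $d\omega^k(v_0,\cdot)$. On the
span of $X_1,\dots,X_m$, the forms with $i\ge1$ are independent by assumption
2), and the $\omega^k$ vanish. Finally, the $\omega^k$ are independent.

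By assumption 3), the projections of $v_0,\dots,v_c$ to $\R^n$ are independent.
Take an affine map $\sigma_{-1}(y)$, $y\in\R^{m-1}$, with
$\sigma_{-1}(0)=(x^0,0)$, whose projection to $\R^n$ is complementary to their
span. We construct by induction analytic maps
$\sigma_j(y,\tau_0,\dots,\tau_j)$, $0\le j\le c$. For $i\le j$, the vector
$\partial\sigma_j/\partial\tau_i$ will be annihilated by all $\omega^k$, and
will equal $v_i$ at the origin.

Consider the linear equations
$$\omega^k(W)=0,\qquad d\omega^k(V_i,W)=0,\qquad k<c,\quad 0\le i<j,$$
for a vector $W$ at a point $\sigma$. The forms (\ref{polar}) are independent,
so these equations have full rank for $\sigma$ near $(x^0,0)$ and $V_i$ near
$v_i$. Hence they have an analytic solution $W_j(\sigma,V_0,\dots,V_{j-1})$ that
equals $v_j$ at the central point. By the Cauchy--Kovalevskaya theorem, the
problem
$$\frac{\partial\sigma_j}{\partial\tau_j}
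=W_j\Bigl(\sigma_j,\frac{\partial\sigma_j}{\partial\tau_0},\dots,
\frac{\partial\sigma_j}{\partial\tau_{j-1}}\Bigr),\qquad
\sigma_j|_{\tau_j=0}=\sigma_{j-1}$$
has a local analytic solution. For $i<j$,
$$\frac{\partial}{\partial\tau_j}\,
\omega^k\Bigl(\frac{\partial\sigma_j}{\partial\tau_i}\Bigr)
=\frac{\partial}{\partial\tau_i}\,\omega^k(W_j)
+d\omega^k\Bigl(W_j,\frac{\partial\sigma_j}{\partial\tau_i}\Bigr)=0 .$$
This completes the induction.

The projection of $\sigma_c$ to $\R^n$ is a local diffeomorphism. Its inverse
makes $y$ and $p$ functions of $x$. The forms $\omega^k$ vanish on the level
sets of $y$, which gives 2). At $x^0$ the level set is tangent to the
projections of $v_0,\dots,v_c$, which gives 1). The lemma is proved.

\medskip
Write $y=(y_1,\dots,y_{m-1})$, and let ${\cal B}$ be the common kernel of $dy$
and $\theta^c$. It has dimension $c$ and is annihilated by all $\theta^k$. By
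(\ref{var}), the forms
\begin{equation}\label{forms}
\dot\omega^1,\dots,\dot\omega^{c-1},\ \dot\theta^c
\end{equation}
are combinations of $dx_1,\dots,dx_n$. Their restrictions to ${\cal B}$ are
$(\Omega^k-p_k\Omega^c)(dx',a)$ and $\Omega^c(dx',a)$. By assumption 3), these
restrictions are independent for $(x,u)$ near $(x^0,u^0)$. So $dy$, $\theta^c$
and the forms (\ref{forms}) span all $dx_r$.

Pass to an open subset of this neighborhood on which all the ranks below are
constant. The image of the map $(x,u)\mapsto(x,\dot y)$ is then locally a
manifold $Z$. Let $U$ be the codistribution on $Z$ spanned by $dy$, $d\dot y$
and $\theta^c$. By part 2) of lemma 4.1, $U$ contains
$\dot\omega^1,\dots,\dot\omega^{c-1}$. Hence the kernel of $U$ has dimension at
most one, and so $U$ is integrable.

Consequently there is locally a function $y_m$ on $Z$ such that $U$ is spanned
by $dy$, $d\dot y$ and $dy_m$. Then $\dot\theta^c$, and hence every $dx_r$, is a
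combination of
$$dy,\quad d\dot y,\quad d\ddot y,\quad dy_m,\quad d\dot y_m .$$
On an open set, $x$ is therefore a function of $y,\dot y,\ddot y,y_m,\dot y_m$.
The control $u=\dot x'$ is found by one more differentiation. So $(y,y_m)$ is a
flat output. Theorems 2.2 and 1.3 are proved.

\sect{5. Appendix.}

\st{Lemma 5.1.} {\sl Let $\fM$ be a module over a left Noetherian ring, and let
$\nabla:\fM\to\fM$ be additive. Let $\fA_0\subset\fA_1\subset\dots$ be
submodules with $\nabla\fA_N\subset\fA_{N+1}$. Let $\fZ$ be a finitely generated
submodule with $\nabla\fZ\subset\fZ+\fA_0$. Then there is $N\ge1$ such that
$\nabla^N(\fZ\cap\fA_0)\subset\fA_{N-1}$.}

\st{Proof of lemma 5.1.} By induction, $\nabla^N\fZ\subset\fZ+\fA_{N-1}$ for all
$N\ge1$. The module $\fZ$ is Noetherian, so $\fZ\cap\fA_N=\fZ\cap\fA_{N-1}$ for
some $N$. For this $N$ and for $\gamma\in\fZ\cap\fA_0$ we get
$$\nabla^N\gamma\in(\fZ+\fA_{N-1})\cap\fA_N
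=(\fZ\cap\fA_N)+\fA_{N-1}=\fA_{N-1}.$$

The next lemma is a standard fact of differential algebra.

\st{Lemma 5.2.} {\sl Let $B$ be a commutative $\Q$-algebra with a family of
derivations. A differential ideal $J$ that is disjoint from a multiplicative set
is contained in a prime differential ideal disjoint from the same set.}

\st{Proof of lemma 5.2.} Take a prime ideal that contains $J$ and avoids the
set. Inside it take a prime ideal ${\mathfrak p}$ that is minimal over $J$. For
each derivation $\partial_*$, consider the homomorphism
$$B\to(B/{\mathfrak p})[[T]],\qquad
h\mapsto\sum_k\frac{\partial_*^kh}{k!}\,T^k .$$
Its kernel is a prime ideal between $J$ and ${\mathfrak p}$, so it equals
${\mathfrak p}$. Hence $\partial_*{\mathfrak p}\subset{\mathfrak p}$.

\begin{thebibliography}{99}

\bibitem{AP} D. Avanessoff, J.-B. Pomet, Flatness and Monge parameterization of
two-input systems, control-affine with 4 states or general with 3 states, ESAIM
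Control Optim. Calc. Var. 13 (2007), 237--264; arXiv:math/0505443.

\bibitem{BCG} R.L. Bryant, S.S. Chern, R.B. Gardner, H.L. Goldschmidt,
P.A. Griffiths, Exterior Differential Systems, Springer, 1991.

\bibitem{Car} \'E. Cartan, Sur l'\'equivalence absolue de certains syst\`emes
d'\'equations diff\'erentielles et sur certaines familles de courbes, Bull. Soc.
Math. France 42 (1914), 12--48.

\bibitem{CLM} B. Charlet, J. L\'evine, R. Marino, On dynamic feedback
linearization, Systems Control Lett. 13 (1989), 143--151.

\bibitem{FLMR} M. Fliess, J. L\'evine, Ph. Martin, P. Rouchon, Flatness and
defect of non-linear systems: introductory theory and examples, Internat. J.
Control 61 (1995), 1327--1361.

\bibitem{FLMRopen} M. Fliess, J. L\'evine, Ph. Martin, P. Rouchon, Some open
questions related to flat nonlinear systems, in: Open Problems in Mathematical
Systems and Control Theory, Springer, 1999.

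\bibitem{Gro} M. Gromov, Carnot--Carath\'eodory spaces seen from within, in:
Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{GKS} C. Gst\"ottner, B. Kolar, M. Sch\"oberl, Necessary and sufficient
conditions for the linearizability of two-input systems by a two-dimensional
endogenous dynamic feedback, arXiv:2106.14722.

\bibitem{HGS} G. Hartl, C. Gst\"ottner, M. Sch\"oberl, On the linearization of
flat multi-input systems via prolongations, arXiv:2602.17562.

\bibitem{Hil} D. Hilbert, \"Uber den Begriff der Klasse von
Differentialgleichungen, Math. Ann. 73 (1912), 95--108.

\bibitem{JR} B. Jakubczyk, W. Respondek, On linearization of control systems,
Bull. Acad. Polon. Sci. S\'er. Sci. Math. 28 (1980), 517--522.

\bibitem{Joh} J. Johnson, K\"ahler differentials and differential algebra, Ann.
of Math. 89 (1969), 92--98.

\bibitem{Kas} M. Kashiwara, $D$-modules and Microlocal Calculus, Amer. Math.
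Soc., 2003.

\bibitem{Kor} V.I. Korobov, Controllability and stability of certain nonlinear
systems, Differ. Uravn. 9 (1973), 614--619.

\bibitem{KP} V.I. Korobov, S.S. Pavlichkov, The solution of the global
controllability problem for the triangular systems in the singular case, arXiv
preprint, September 2005.

\bibitem{Lev} J. L\'evine, Differential flatness by pure prolongation: necessary
and sufficient conditions, arXiv:2303.17761.

\bibitem{MR1} Ph. Martin, P. Rouchon, Feedback linearization and driftless
systems, Math. Control Signals Systems 7 (1994), 235--254.

\bibitem{MR2} Ph. Martin, P. Rouchon, Any (controllable) driftless system with
$m$ inputs and $m+2$ states is flat, Proc. 34th IEEE Conf. Decision and Control,
1995.

\bibitem{NRL} F. Nicolau, W. Respondek, S. Li, Dynamic feedback linearization of
two-input control systems via successive one-fold prolongations,
arXiv:2505.06677.

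\bibitem{Pom} J.-B. Pomet, On dynamic feedback linearization of four-dimensional
affine control systems with two inputs, ESAIM Control Optim. Calc. Var. 2
(1997), 151--230.

\bibitem{Rou} P. Rouchon, Necessary condition and genericity of dynamic feedback
linearization, J. Math. Systems Estim. Control 4 (1994).

\bibitem{Slu} W.M. Sluis, A necessary condition for dynamic feedback
linearization, Systems Control Lett. 21 (1993), 277--283.

\end{thebibliography}

\end{document}
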